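\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{nb}[theorem]{Note}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}

\title{Bayes-Optimal Weakly Convex Regularisers:\\ Compressed Sensing without Spurious Critical Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

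\begin{document}
\maketitle

\begin{abstract}
Convex regularisation has no spurious critical points, but in high-dimensional compressed sensing it misses the Bayes risk unless a log-concavity condition holds. Non-convex functionals can have a Bayes-optimal local minimiser, but their other critical points have not been controlled. In this paper, we show that the two properties can be combined. Consider Gaussian measurements and any compactly supported i.i.d.\ prior whose Bayes risk has no jump at or above the given noise level. We construct a weakly convex regulariser, paired with a convex fidelity, for which \emph{every} critical point attains the Bayes risk to any prescribed accuracy. Gradient descent then reaches this risk from any bounded initialisation in a dimension-free number of steps. Finally, we prove that a stable guarantee of this kind holds locally uniformly over all noise levels if and only if the Bayes risk has no jump.

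\medskip
\noindent\textbf{Key words:} Inverse problems, weak convexity, critical points, compressed sensing, Bayes risk, graduated non-convexity.
\end{abstract}

\section{Introduction}

Compressed sensing is the task of reconstructing $x^*\in\RR^d$ from $n$ noisy linear measurements
\begin{equation}\label{eq:model}
y=Ax^*+\sigma w,
\end{equation}
where $A$ is random. When $n$ is proportional to $d$, reconstruction methods can be compared down to exact constants. If $x^*$ is drawn from a known prior, the benchmark is the \emph{Bayes risk}, i.e.\ the mean squared error of the posterior mean $\E[x^*\mid A,y]$.

The variational approach replaces this high-dimensional integral with an optimisation problem, whose objective is
\begin{equation}\label{eq:var}
\J_y(x):=\mathcal D(Ax,y)+\R(x).
\end{equation}
Here the \emph{fidelity} $\mathcal D$ and the \emph{regulariser} $\R$ are chosen before $A$ is drawn. A descent method can only be relied upon to find a critical point of $\J_y$. The accuracy that \eqref{eq:var} guarantees is therefore that of its worst critical point.

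\subsection{Motivation and contributions}

For convex $\J_y$ all critical points are minimisers, and the attainable accuracy is well understood. In \cite{AG} a Bayes-optimal convex regulariser was derived heuristically for log-concave priors, and sparse priors were left as a future direction. In \cite{CM} it was proved that convexity is a real obstruction. Under a mild width condition, convex penalised least squares stays a constant away from the Bayes risk whenever a certain Gaussian smoothing of the prior is not log-concave. This barrier was recently extended to rotationally invariant operators in \cite{TYR}.

Results beyond convexity are of two kinds. The first kind controls all critical points, but only up to constant factors in the error \cite{LW}. The second kind is exact, but concerns particular critical points. In \cite{VDGK,LAP}, message passing is used to compute the asymptotics of non-convex estimators. Closest to this work is \cite{CFLM}, where the TAP free energy was shown to have a Bayes-optimal local minimiser. In the computationally easy regime that functional is strongly convex near this point, and descent succeeds after initialisation by approximate message passing (AMP). Its whole landscape is controlled there only for large noise or small $n/d$, when it is globally convex.

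This leaves the following question. \emph{Beyond the convex regime, can \eqref{eq:var} be Bayes optimal at all of its critical points?}

We approach it with the idea of \cite{SBMS}. There, guarantees are proved for all critical points by pairing a convex fidelity with a regulariser $\R=R_{wc}+R_{sc}$. The strongly convex term $R_{sc}$ confines the critical points, and the weakly convex term $R_{wc}$ is free to carry a non-convex prior. The results of \cite{SBMS} concern stability and the limit of vanishing noise. We show that the same class can be statistically optimal at a fixed noise level. For the inverse problem we:
\begin{itemize}
\item[i.] Construct a regulariser in this class whose critical points are all Bayes optimal, provided there is no first-order phase transition at or above the noise level (Theorem~\ref{thm:main}).
\item[ii.] Characterise exactly the priors and sampling ratios for which this is possible locally uniformly over all noise levels (Theorem~\ref{thm:iff}).
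\end{itemize}
For optimisation we:
\begin{itemize}
\item[iii.] Deduce that gradient descent on one fixed objective attains the Bayes risk from every bounded initialisation (Theorem~\ref{thm:gd}).
\end{itemize}

\section{Groundwork}

On both $\RR^d$ and $\RR^n$, we write $u\cdot v$ and $|u|$ for the Euclidean product and norm, and we set
\[
\langle u,v\rangle:=u\cdot v/d,\qquad \|u\|^2:=\langle u,u\rangle .
\]
Gradients, balls, Lipschitz constants and convexity moduli refer to $\langle\cdot,\cdot\rangle$. For example, the gradient of $\frac1d\sum_i\rho(x_i)$ is $(\rho'(x_i))_i$. A function $f$ is \emph{$\gamma$-weakly convex} if $f+\frac\gamma2\|\cdot\|^2$ is convex, which holds if $\nabla f$ is $\gamma$-Lipschitz.

We write $\hat\mu_x$ for the empirical law of the entries of $x$, and $\mathcal W_2$ for the quadratic Wasserstein distance. An event holds \emph{w.h.p.} if its probability tends to one as $d\to\infty$.

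\subsection{Set-up and the Bayes risk}

\begin{assumption}\label{ass}
The numbers $\delta,\sigma>0$ are fixed and $n/d\to\delta$. The law $\pi$ on $\RR$ is fixed, has compact support, and is not a point mass. In \eqref{eq:model}, $x^*$, $A$ and $w$ are independent, with i.i.d.\ entries of laws $\pi$, $N(0,1/n)$ and $N(0,1)$ respectively.
\end{assumption}

We assume this throughout. In particular, $\|A\|_{\op}$ is w.h.p.\ bounded by a constant.

Let $X\sim\pi$, and let $H=X+\sqrt tZ$ with $Z\sim N(0,1)$ independent of $X$. Define the denoiser $\eta_t(h):=\E[X\mid H=h]$, its error $M(t):=\E(X-\eta_t(H))^2$, and the mutual information $I(t):=I(X;H)$. These are smooth, and the following identities are standard \cite{GWSV}:
\begin{equation}\label{eq:scalar}
\eta_t'(H)=\frac{\operatorname{Var}(X\mid H)}{t},\qquad \E\,\eta_t'(H)=\frac{M(t)}t<1,\qquad \E\,\eta_t'(H)^2=M'(t),\qquad I'(t)=-\frac{M(t)}{2t^2}.
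\end{equation}
The potential
\[
\Phi_\sigma(t):=I(t)+\frac\delta2\Big(\log t+\frac{\sigma^2}t\Big)
\]
tends to infinity at both ends of $(0,\infty)$. Its stationary points are the solutions of $t=\sigma^2+M(t)/\delta$.

\begin{theorem}[Bayes risk; \cite{BKMMZ}, see also \cite{RP} and Section 2 of \cite{CM}]\label{thm:replica}
If $\Phi_\sigma$ has a unique minimiser $t_*(\sigma)$, then
\[
\E\big\|x^*-\E[x^*\mid A,y]\big\|^2\longrightarrow e(\sigma):=M(t_*(\sigma)).
\]
This also holds for unbounded priors with finite moments of all orders.
\end{theorem}

\begin{definition}[Transition level]
We call $\sigma$ a \emph{transition level} if $\Phi_\sigma$ has more than one minimiser.
\end{definition}

\begin{nb}\label{nb:jump}
If $\sigma<\sigma'$ then $\Phi_{\sigma'}-\Phi_\sigma$ is strictly decreasing, so no minimiser of $\Phi_\sigma$ exceeds a minimiser of $\Phi_{\sigma'}$. Hence there are at most countably many transition levels. The functions $t_*$ and $e$ jump at each of them and are continuous elsewhere. These levels are the first-order phase transitions of the model.
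\end{nb}

\subsection{Optimality of critical points}

By a \emph{scheme} we mean a choice, for each $d$, of deterministic non-negative $C^1$ functions $\mathcal D$ and $\R$ in \eqref{eq:var}. We ask for a guarantee that survives both inexact optimisation and perturbation of the data.

\begin{definition}[Optimal scheme]\label{def:opt}
Let $\sigma$ not be a transition level. A scheme is \emph{$(\eps,\iota)$-optimal at $\sigma$} if, w.h.p., for all $x\in\RR^d$ and $y'\in\RR^n$,
\[
\|y'-y\|\leqslant\iota\ \text{ and }\ \|\nabla\J_{y'}(x)\|\leqslant\iota\quad\Longrightarrow\quad\|x-x^*\|^2\leqslant e(\sigma)+\eps .
\]
\end{definition}

\section{Inverse problem guarantees}

\subsection{Bayes optimality of all critical points}

\begin{theorem}[No spurious critical points]\label{thm:main}
Suppose that $[\sigma,\infty)$ contains no transition level, and let $\eps>0$. Then there are constants $p\geqslant2$ and $\iota,L>0$, independent of $d$, and regularisers $\R=R_{wc}+R_{sc}$, such that
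\[
\J_y(x)=\tfrac1p\|y-Ax\|^p+\R(x)
\]
is $(\eps,\iota)$-optimal at $\sigma$. Moreover:
\begin{itemize}
\item[(1)] $R_{wc}$ and $R_{sc}$ have $L$-Lipschitz gradients, so $\R$ is weakly convex;
\item[(2)] $R_{wc}$ is $L$-Lipschitz with values in $[0,L]$;
\item[(3)] $R_{sc}$ is non-negative and $L^{-1}$-strongly convex, with $R_{sc}(0)\leqslant L$.
\end{itemize}
\end{theorem}
\begin{proof}
The construction is given in Section~\ref{sec:constr} and verified in Appendix~\ref{ap:main}.
\end{proof}

In words: every point at which the gradient is small, whether or not it is a local minimiser, reconstructs $x^*$ as well as the posterior mean does, up to $\eps$.

\begin{example}\label{ex}
If $M'<\delta$ everywhere, then $t-M(t)/\delta$ is strictly increasing and there are no transition levels.

(a) Since $\eta_t'(H)=\operatorname{Var}(Z\mid H)$, we have $M'\leqslant\E Z^4=3$. So for $\delta>3$ the theorem applies to every $\pi$ and every $\sigma$.

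(b) Let $X$ be uniform on $\{\pm1\}$. Then $\eta_t'(h)=t^{-1}\operatorname{sech}^2(h/t)$, and the density of $H$ is at most $0.4\,t^{-1/2}e^{-1/(2t)}\cosh(h/t)$. Using $\int\operatorname{sech}^3<1.58$,
\[
M'(t)\leqslant0.632\,t^{-3/2}e^{-1/(2t)}\leqslant0.632\,(3/e)^{3/2}<3/4 .
\]
So the theorem applies for all $\delta\geqslant3/4$ and all $\sigma$, which includes underdetermined problems. If also $\sigma^2<1/3$, then $M(1)\leqslant1/2$ gives $t_*<1$. In that case $\pi*N(0,t_*)$ is not log-concave, and the convex barrier of \cite{CM} lies strictly above $e(\sigma)$.
\end{example}

\subsection{Phase transitions are the only obstruction}

\begin{theorem}[Characterisation]\label{thm:iff}
For given $\pi$ and $\delta$, the following are equivalent.
\begin{itemize}
\item[(a)] There is no transition level.
\item[(b)] For every $\eps>0$ and compact interval $\Sigma\subset(0,\infty)$ there is $\iota>0$ such that, at each $\sigma\in\Sigma$ which is not a transition level, some scheme is $(\eps,\iota)$-optimal.
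\end{itemize}
When they hold, the schemes may be taken as in Theorem~\ref{thm:main}.
\end{theorem}
\begin{proof}
See Appendix~\ref{ap:rest}.
\end{proof}

In words: convex regularisation can be optimal at all noise levels only for log-concave priors \cite{CM}, whereas weakly convex regularisation needs only a continuous Bayes risk.

\begin{nb}\label{nb:scope}
The necessity in Theorem~\ref{thm:iff} uses the uniformity of $\iota$ in $\sigma$. We make no claim about a single noise level lying below a transition. At such a level, Bayes-AMP may or may not be optimal. Where it is not, an efficiently computable version of Theorem~\ref{thm:main} would contradict Conjecture 1.1 of \cite{CM}.
\end{nb}

\section{Optimisation guarantees}

\begin{theorem}[Gradient descent from any initialisation]\label{thm:gd}
Take the scheme of Theorem~\ref{thm:main} and let $r>0$. There are $\tau>0$ and $T<\infty$, independent of $d$, such that the following holds w.h.p. For every $x^0$ with $\|x^0\|\leqslant r$, the iteration $x^{j+1}=x^j-\tau\nabla\J_y(x^j)$ meets the stopping rule $\|\nabla\J_y(x^j)\|\leqslant\iota$ within $T$ steps, and at that step $\|x^j-x^*\|^2\leqslant e(\sigma)+\eps$.
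\end{theorem}
\begin{proof}
See Appendix~\ref{ap:rest}.
\end{proof}

\begin{nb}
The initialisation may depend adversarially on $A$, $y$ and $x^*$. The regulariser below is a function of a bounded number of coordinate averages, so $\nabla\R$ costs $O(d)$ evaluations of fixed scalar functions.
\end{nb}

\section{Constructing a weakly convex regulariser}\label{sec:constr}

As in graduated non-convexity \cite{BZ}, we join a convex problem to the desired one by a path of penalties. We then build the entire path into one regulariser. In this section and in Appendices~\ref{ap:path}--\ref{ap:main}, the hypothesis of Theorem~\ref{thm:main} is in force. We write $t_*:=t_*(\sigma)$ and $D(x):=\frac12\|y-Ax\|^2$.

\subsection{Smoothing the prior}

Draw $\zeta\sim N(0,I_d)$ independently of everything else. It will be frozen at the end of the proof. For $s>0$ put
\begin{equation}\label{eq:dither}
z^*:=x^*+\sqrt s\,\zeta,\qquad y_s:=y+\sqrt s\,A\zeta=Az^*+\sigma w .
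\end{equation}
This is the model \eqref{eq:model} with prior $\pi_s:=\pi*N(0,s)$. Its residual is unchanged, since $y_s-A(x+\sqrt s\zeta)=y-Ax$.

Let $X_s\sim\pi_s$. Write $\eta_{s,t}$, $M_s$ and $\Phi_{s,\sigma}$ for the denoiser, error and potential of $\pi_s$; the identities \eqref{eq:scalar} hold for them too. The first step is to show that smoothing never creates a phase transition.

\begin{lemma}[A stable path]\label{lem:path}
For each $s>0$, $\Phi_{s,\sigma}$ has a unique minimiser $t_s$. It is the largest solution of $t=\sigma^2+M_s(t)/\delta$, and $M_s'(t_s)<\delta$. The map $s\mapsto t_s$ is smooth with positive derivative, and $M_s(t_s)\to e(\sigma)$ as $s\downarrow0$.
\end{lemma}
\begin{proof}
See Appendix~\ref{ap:path}.
\end{proof}

Put
\[
f_s:=\eta_{s,t_s},\qquad a_s:=\frac{\sigma^2}{t_s},\qquad E_s:=\frac{\delta\sigma^4}{2t_s},\qquad \nu_s:=\operatorname{Law}\big(f_s(X_s+\sqrt{t_s}Z)\big).
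\]
The map $f_s$ is an increasing diffeomorphism of $\RR$. Following \cite{Gri,AG}, we define a scalar penalty $\rho_s$ by
\[
\rho_s'(f_s(h))=a_s\big(h-f_s(h)\big),\qquad \int\rho_s\,d\nu_s=0 .
\]
It is weakly convex, and it is strongly convex for large $s$ (Appendix~\ref{ap:path}). Finally, let
\[
P_s(x):=\frac1d\sum_{i=1}^d\rho_s(x_i+\sqrt s\,\zeta_i),\qquad W_s(x):=\mathcal W_2(\hat\mu_{x+\sqrt s\zeta},\nu_s),\qquad x_s:=\E[z^*\mid A,y_s]-\sqrt s\,\zeta .
\]

Fix an interval $\Sc=[s_-,s_+]\subset(0,\infty)$ such that $M_{s_-}(t_{s_-})\leqslant e(\sigma)+\eps/2$ and $\rho_{s_+}$ is strongly convex. From now on $c$ and $C$ denote positive constants, which may change from line to line and are uniform in $s\in\Sc$ and $d$.

\begin{proposition}[The Bayes points]\label{prop:point}
For each $s\in\Sc$, in probability,
\[
\|x_s-x^*\|^2\to M_s(t_s),\quad D(x_s)\to E_s,\quad W_s(x_s)\to0,\quad P_s(x_s)\to0,\quad\|\nabla(D+P_s)(x_s)\|\to0 .
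\]
Moreover, $\|\nabla D(x_s)\|\geqslant c$ w.h.p.
\end{proposition}

\begin{proposition}[Local convexity]\label{prop:local}
There is $r_0>0$ such that, for each $s\in\Sc$, w.h.p.\ $D+P_s$ is $c$-strongly convex on the closed ball of radius $r_0$ about $x_s$.
\end{proposition}

\begin{proposition}[Rigidity]\label{prop:rigid}
There is $\kappa>0$ such that, for each $s\in\Sc$, w.h.p.\ every $x$ with $W_s(x)\leqslant\kappa$ and $D(x)\leqslant E_s+\kappa$ satisfies $\|x-x_s\|\leqslant r_0$.
\end{proposition}

These are proved in Appendices~\ref{ap:point}, \ref{ap:local} and~\ref{ap:rigid}. Proposition~\ref{prop:local} is an analogue of the local convexity theorem of \cite{CFLM}. We use the method of that paper and of \cite{Cel}, namely Gaussian comparison conditional on AMP. The uniform concentration step in Proposition~\ref{prop:rigid} adapts an idea from spin glass theory \cite{Sub,CPS}.

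\subsection{The regulariser}

We need cut-off functions $\chi_s:\RR^d\to[0,1]$, with $C$-Lipschitz gradients bounded by $C$, such that for some $\kappa'>0$
\begin{equation}\label{eq:cutoff}
\chi_s=1\ \text{ on }\{W_s\leqslant\kappa'\},\qquad\chi_s=0\ \text{ on }\{W_s\geqslant\kappa\}.
\end{equation}
They are built from finitely many coordinate averages in Appendix~\ref{ap:main}. Take a grid $s_k=s_+-k\Delta$, $0\leqslant k\leqslant N$, with $s_N=s_-$, and abbreviate a subscript $s_k$ to $k$.

\begin{definition}\label{def:R}
Given $\alpha\in(0,1)$ and $p>2$, put $\Lambda_k:=(2E_k)^{p/2-1}$ and $U_k:=\frac12\chi_k\,(\alpha-P_k)_+^2$. Up to additive constants which make them non-negative,
\[
R_{sc}:=\Lambda_0P_0,\qquad R_{wc}:=-\sum_{k=1}^N\Lambda_kU_k .
\]
\end{definition}

The mechanism is as follows. The fidelity has gradient $(2D)^{p/2-1}\nabla D$, and the weights $\Lambda_k$ increase with $k$. Let $U_k$ be the last term that is non-zero at a critical point. For large $p$, this term can balance the fidelity only if $D$ is at most about $E_k$. Rigidity and local convexity then place the point close to $x_k$. But $U_{k+1}$ is non-zero there, so we must have $k=N$.

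\section{Conclusions}

We have shown that a variational method can keep the main guarantee of convexity, that every critical point is a good reconstruction, while attaining the Bayes risk for priors that are far from log-concave. Across noise levels, first-order phase transitions are the only obstruction.

Several questions remain. Our constants are independent of the dimension, but we have not made them practical, and $p$ grows as $\eps\to0$. We do not know whether $p=2$, or a separable regulariser, would suffice. It is also open whether Theorem~\ref{thm:main} extends to the noise levels below a transition at which Bayes-AMP is optimal (Note~\ref{nb:scope}), or to structured operators and priors with dependent coordinates.

\appendix

\section{Proof of Lemma~\ref{lem:path} and regularity of the path}\label{ap:path}

Put $u:=t+s$ and $\lambda:=t/u\in(0,1)$. Conditioning one Gaussian on the sum of two gives
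\begin{equation}\label{eq:smoothed}
\eta_{s,t}(h)=(1-\lambda)h+\lambda\eta_u(h),\qquad M_s(t)=t-\frac{t^2}u+\frac{t^2}{u^2}M(u).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:path}]
By Note~\ref{nb:jump}, $t_*(\cdot)$ is continuous and non-decreasing on $[\sigma,\infty)$. It is unbounded, and $\psi(t):=t-M(t)/\delta$ satisfies $\psi(t_*(\sigma'))=\sigma'^2$. Hence $\psi$ is strictly increasing on $[t_*,\infty)$, and $M'\leqslant\delta$ there.

Revealing the added Gaussian can only reduce the error, so $M_s\geqslant M$. By \eqref{eq:scalar}, $\Phi_{s,\sigma}-\Phi_\sigma$ is therefore non-increasing. For $t<t_*$ we get
\[
\Phi_{s,\sigma}(t)-\Phi_{s,\sigma}(t_*)\geqslant\Phi_\sigma(t)-\Phi_\sigma(t_*)>0 .
\]
So every minimiser of $\Phi_{s,\sigma}$ lies in $[t_*,\infty)$.

Let $t\geqslant t_*$ solve $t=\sigma^2+M_s(t)/\delta$. Put $Y:=\eta_u'(X+\sqrt uZ)$ and $\beta:=1-\E Y>0$. The equation reads $1-\lambda\beta=\delta(1-\sigma^2/t)$, so $\lambda\beta>1-\delta$. Since $\E Y^2=M'(u)\leqslant\delta$,
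\[
M_s'(t)-\delta=\E(1-\lambda+\lambda Y)^2-\delta\leqslant(1-\lambda)\big[(1+\lambda)(1-\delta)-2\lambda\beta\big]<0 .
\]
The last step is immediate if $\delta\geqslant1$, and follows from $\lambda\beta>1-\delta$ otherwise.

Thus $t-\sigma^2-M_s(t)/\delta$ has positive derivative at each of its zeros in $[t_*,\infty)$, so it has only one such zero $t_s$. This proves the first three claims.

By \eqref{eq:smoothed}, $\partial_sM_s(t)=\lambda^2\E(1-Y)^2>0$. The implicit function theorem shows that $t_s$ is smooth with positive derivative. Its limit as $s\downarrow0$ lies in $[t_*,\infty)$ and solves $\psi(t)=\sigma^2$, so it equals $t_*$. Hence $M_s(t_s)=\delta(t_s-\sigma^2)\to e(\sigma)$.
\end{proof}

We record the bounds used later. Since $\pi$ has compact support, $0\leqslant\eta_u'\leqslant\operatorname{diam}(\operatorname{supp}\pi)^2/u$. Also
\begin{equation}\label{eq:rho2}
a_s+\rho_s''(f_s(h))=a_s/f_s'(h).
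\end{equation}
For large $s$, \eqref{eq:smoothed} gives $\sup f_s'<1$, and so $\rho_s$ is strongly convex.

The function $\eta_u(h)$ is the mean of the law proportional to $e^{hx/u-x^2/(2u)}\pi(dx)$. For $u$ in a compact set, its $h$-derivatives are therefore bounded and its $u$-derivative is $O(1+|h|)$. Consequently, on $\Sc$,
\begin{equation}\label{eq:reg}
c\leqslant f_s'\leqslant C,\qquad|\rho_s''|+|\rho_s'''|\leqslant C,\qquad|\partial_s\rho_s'(z)|\leqslant C(1+|z|),\qquad-C\leqslant\frac{dE_s}{ds}\leqslant-c .
\end{equation}
Coupling through the same $X$ and the same Gaussians shows that $s\mapsto\nu_s$ is $\mathcal W_2$-Lipschitz. Hence $s\mapsto\rho_s(0)$ is Lipschitz too. For $\|\zeta\|\leqslant2$ and $x$ in a fixed ball, it follows that
\begin{equation}\label{eq:lips}
|P_s(x)-P_{s'}(x)|+\|\nabla P_s(x)-\nabla P_{s'}(x)\|+|W_s(x)-W_{s'}(x)|\leqslant C|s-s'| .
\end{equation}

\section{Proof of Proposition~\ref{prop:point}}\label{ap:point}

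In Appendices~\ref{ap:point}--\ref{ap:rigid} we fix $s\in\Sc$ and drop it from $t_s,f_s,a_s,\rho_s,\nu_s$. We work in the model \eqref{eq:dither}, with the variable $z=x+\sqrt s\zeta$, and write $m:=\E[z^*\mid A,y_s]$. The symbol $o(1)$ denotes convergence to zero in probability as $d\to\infty$. The symbol $o_k(1)$ denotes the same when first $d\to\infty$ and then $k\to\infty$.

Let $\tau_0:=\sigma^2+\E X_s^2/\delta$ and $\tau_{j+1}:=\sigma^2+M_s(\tau_j)/\delta$. This sequence decreases strictly to the largest fixed point, which is $t$. Bayes-AMP starts from $z^0=0$, $\mathsf r^0=y_s$, and iterates
\[
h^j=z^j+A^\top\mathsf r^j,\qquad z^{j+1}=\eta_{s,\tau_j}(h^j),\qquad\mathsf r^{j+1}=y_s-Az^{j+1}+c_j\mathsf r^j,\qquad c_j=\frac1n\sum_i\eta_{s,\tau_j}'(h^j_i).
\]

We use state evolution in the following form \cite[Theorem 1 and Lemma 1]{BM}. For fixed $k$, the empirical law of $(z_i^*,h_i^0-z_i^*,\dots,h_i^k-z_i^*)$ converges in probability, together with all moments, to that of $(X_s,G_0,\dots,G_k)$. Here $(G_j)$ is centred Gaussian and independent of $X_s$, and
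\begin{equation}\label{eq:SE}
\E\,G_iG_j=\lim\frac{\mathsf r^i\cdot\mathsf r^j}n=\sigma^2+\lim\frac{(z^*-z^i)\cdot(z^*-z^j)}n=\tau_{\max(i,j)} .
\end{equation}
The last equality follows by induction. If it holds up to index $j$, then $X_s+G_j$ is a sufficient statistic for $X_s$ among $(X_s+G_i)_{i\leqslant j}$. The error of the next estimate is then orthogonal to it and to all earlier estimates.

The errors $\|z^k-z^*\|^2$ are bounded by polynomials in $\|A\|_{\op}$, $\|z^*\|$ and $\|w\|$, so they are uniformly integrable. By orthogonality of the conditional expectation, Theorem~\ref{thm:replica} and Lemma~\ref{lem:path},
\[
\E\|z^k-m\|^2\longrightarrow M_s(\tau_{k-1})-M_s(t).
\]
Thus $\|z^k-m\|=o_k(1)$.

By \eqref{eq:SE}, both $\|z^{k+1}-z^k\|$ and $\|\mathsf r^k-\mathsf r^{k-1}\|$ are $o_k(1)$. Also $c_k=M_s(t)/(\delta t)+o_k(1)=1-a+o_k(1)$. Up to errors of norm $o_k(1)$, we therefore have
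\[
m\approx z^k\approx f(h^k),\qquad y_s-Am\approx a\,\mathsf r^k,\qquad A^\top(y_s-Am)\approx a\big(h^k-f(h^k)\big)\approx\rho'(m).
\]
Since $m$ does not depend on $k$, the five limits follow; for $D$ we use $\frac12a^2\delta t=E_s$. Finally,
\[
\|\nabla D(x_s)\|^2\to\int(\rho')^2\,d\nu=a^2\big(t-M_s(t)\big),
\]
which is positive and continuous on $\Sc$. \qed

\section{Proof of Proposition~\ref{prop:local}}\label{ap:local}

We use Gordon's comparison inequality \cite{Gor,TOH} in the following form. Let $G\in\RR^{n_1\times n_2}$, $g\in\RR^{n_1}$ and $\xi\in\RR^{n_2}$ have independent standard Gaussian entries. Let $\bar u:\mathcal K\to\RR^{n_2}$ and $\phi:\mathcal K\to\RR$ be continuous on a compact set $\mathcal K$. Then, for each $\ell\in\RR$,
\begin{equation}\label{eq:gordon}
\PP\Big(\min_{\mathcal K}\big\{|G\bar u|^2+\phi\big\}<\ell\Big)\leqslant2\,\PP\Big(\min_{\mathcal K}\big\{(|g||\bar u|-\xi\cdot\bar u)_+^2+\phi\big\}\leqslant\ell\Big).
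\end{equation}
This is the usual min-max form applied to $|G\bar u|^2=\max_v\{2v\cdot G\bar u-|v|^2\}$, and it requires no convexity.

The Hessian of $D+P_s$ is $A^\top A+\operatorname{diag}\rho''(z)$. Since $\|m-f(h^k)\|=o_k(1)$, it suffices to find $c$ and $r_0$, independent of $k$, such that
\begin{equation}\label{eq:hess}
|Au|^2+\sum_i\rho''(z_i)u_i^2\geqslant c\quad\text{on}\quad\mathcal K:=\big\{(u,z):|u|=1,\ \|z-f(h^k)\|\leqslant2r_0\big\},
\end{equation}
with probability tending to one as $d\to\infty$ and then $k\to\infty$.

\paragraph{Step 1: a dual parameter.}
Let $H=X_s+\sqrt tZ$ and $\omega_b(h):=1/(b+\rho''(f(h)))$, so that $\omega_a=f'/a$ by \eqref{eq:rho2}. Define
\[
\theta_1(b):=\frac{b\,\E\,\omega_b(H)}{\delta(1-b)},\qquad\theta_2(b):=\frac b\delta\,\E[\omega_b(H)f'(H)].
\]
As $\E f'(H)=\delta(1-a)$, we have $\theta_1(a)=1$. Also $\theta_2(a)=M_s'(t)/\delta<1$, and
\[
\frac d{db}\Big[\frac b\delta\E\,\omega_b(H)-(1-b)\Big]_{b=a}=\frac{\delta-M_s'(t)}{a\delta}>0 .
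\]
So we can fix $b\in(0,a)$, close to $a$, with $b+\rho''\geqslant c$ and $\max(\theta_1(b),\theta_2(b))\leqslant1-c$. By compactness, $c$ is uniform on $\Sc$.

\paragraph{Step 2: conditioning.}
The matrix $B:=[A,\ w/\sqrt n]$ has i.i.d.\ $N(0,1/n)$ entries and is independent of $z^*$. Put $v^j:=(z^*-z^j,\sigma\sqrt n)\in\RR^{d+1}$. Then $Bv^0=\mathsf r^0$ and $Bv^j=\mathsf r^j-c_{j-1}\mathsf r^{j-1}$.

Let $\mathsf P$ and $\mathsf Q$ be the orthogonal projections onto the spans of $(\mathsf r^j)_{j\leqslant k}$ and $(v^j)_{j\leqslant k}$ respectively. Then $(I-\mathsf P)B\mathsf Q=0$.

Condition on $z^*$ and on $Bv^j$, $B^\top\mathsf r^j$ for $j\leqslant k$. Each of these linear measurements of $B$ is chosen as a function of the previous ones. So, as in \cite{BM}, $(I-\mathsf P)B(I-\mathsf Q)$ has the conditional law of $(I-\mathsf P)B'(I-\mathsf Q)$, where $B'$ is an independent copy of $B$. With $\bar u:=(I-\mathsf Q)(u,0)$, we may thus write
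\[
|Au|^2=|\mathsf PAu|^2+|(I-\mathsf P)B'\bar u|^2 ,
\]
and the first term is determined by the conditioning.

Define
\[
e_j:=\frac{v^j-v^{j+1}}{\sqrt{n(\tau_j-\tau_{j+1})}}\quad(j<k),\qquad e_k:=\frac{v^k}{\sqrt{n\tau_k}} .
\]
Define $\mathsf o_j$ from $(\mathsf r^j)$, and $g_j$ from $(h^j-z^*)$, by the same formulas. By \eqref{eq:SE}, the families $(e_j)$ and $(\mathsf o_j)$ are asymptotically orthonormal.

Put $\alpha_j:=e_j\cdot(u,0)$ and $\beta_j:=g_j\cdot u$. Since $A^\top\mathsf r^j=(h^j-z^*)+(z^*-z^j)$, we have $\mathsf o_j\cdot Au=\alpha_j+\beta_j$. Hence, uniformly over $|u|=1$,
\[
|\mathsf PAu|^2=\sum_{j\leqslant k}(\alpha_j+\beta_j)^2+o(1),\qquad|\bar u|^2=1-\sum_{j\leqslant k}\alpha_j^2+o(1).
\]

\paragraph{Step 3: comparison.}
Apply \eqref{eq:gordon} conditionally, with $n_1=n-k-1$ and $n_2=d+1$. Put $g_{k+1}:=(\xi_1,\dots,\xi_d)/\sqrt n$ and $\beta_{k+1}:=g_{k+1}\cdot u$. We have $|g|/\sqrt n\to1$ and $|\mathsf Q\xi|/\sqrt n\to0$. So, up to $o(1)$, it suffices to bound from below
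\[
(|\bar u|-\beta_{k+1})_+^2+\sum_{j\leqslant k}(\alpha_j+\beta_j)^2+\sum_i\rho''(z_i)u_i^2 .
\]
We use the elementary inequalities
\[
(\alpha_j+\beta_j)^2\geqslant b\alpha_j^2-\tfrac b{1-b}\beta_j^2\quad(j<k),\qquad(|\bar u|-\beta_{k+1})_+^2\geqslant b|\bar u|^2-\tfrac b{1-b}\beta_{k+1}^2 .
\]
We discard the term $(\alpha_k+\beta_k)^2$, and we replace $z^k$ by $f(h^k)$ in $\alpha_k$ at a cost $o_k(1)$. This leaves the lower bound
\begin{equation}\label{eq:finrank}
u\cdot K_zu-\sum_{j=0}^{k+1}(\psi_j\cdot u)^2-o_k(1),
\end{equation}
where
\[
K_z:=\operatorname{diag}(b+\rho''(z)),\qquad\psi_k:=\sqrt{\tfrac b{n\tau_k}}\,\big(z^*-f(h^k)\big),\qquad\psi_j:=\sqrt{\tfrac b{1-b}}\,g_j\quad(j\neq k).
\]

\paragraph{Step 4: the finite-rank term.}
Let $\Gamma_z$ be the matrix $(\psi_i\cdot K_z^{-1}\psi_j)_{ij}$. Then $\sum_j(\psi_j\cdot u)^2\leqslant\|\Gamma_z\|_{\op}\,u\cdot K_zu$.

By \eqref{eq:SE}, the increments $G_j-G_{j+1}$, $j<k$, are independent of each other and of $(X_s,G_k)$. The vector $\xi$ is independent of everything else. So at $z=f(h^k)$ the matrix $\Gamma_z$ converges to a diagonal matrix, with entries
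\[
\frac{b\,\E\,\omega_b(X_s+G_k)}{\delta(1-b)}\quad(j\neq k),\qquad\frac b{\delta\tau_k}\E\big[\omega_b(X_s+G_k)\,(X_s-f(X_s+G_k))^2\big]\quad(j=k).
\]
As $k\to\infty$ these tend to $\theta_1(b)$ and $\theta_2(b)$, because $\operatorname{Var}(X_s\mid H)=tf'(H)$.

Now let $\psi=\sum_j\gamma_j\psi_j$ with $\sum_j\gamma_j^2=1$. The entries of $\sqrt d\,\psi$ converge in law, with moments, to a Gaussian of bounded variance plus a bounded multiple of $X_s-f(X_s+G_k)$. Their empirical fourth moment is a polynomial in $\gamma$ with convergent coefficients. So it is w.h.p.\ at most $C$ for all such $\gamma$, with $C$ independent of $k$. By Cauchy--Schwarz and \eqref{eq:reg},
\[
\|\Gamma_z-\Gamma_{f(h^k)}\|_{\op}\leqslant C\|z-f(h^k)\|\leqslant2Cr_0 .
\]
For small $r_0$ and large $k$, we get $\|\Gamma_z\|_{\op}\leqslant1-c$ on $\mathcal K$ w.h.p. Then \eqref{eq:finrank} is at least $c-o_k(1)$, which proves \eqref{eq:hess}. \qed

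\section{Proof of Proposition~\ref{prop:rigid}}\label{ap:rigid}

Write $\tilde D(z):=\frac12\|y_s-Az\|^2$ and $q:=\int z^2\,d\nu=\E X_s^2-M_s(t)$. Call $z$ a \emph{candidate} if $\mathcal W_2(\hat\mu_z,\nu)\leqslant\kappa$ and $\tilde D(z)\leqslant E_s+\kappa$. By Proposition~\ref{prop:point}, $m$ is w.h.p.\ a candidate. So it suffices to show that all candidates lie within $r_0/2$ of one point. We first show that each candidate is close to the mean of a law near the posterior. We then locate all such means using held-out measurements.

Let $\B$ be the ball about $0$ of radius $1+(\E X_{s_+}^2)^{1/2}$. It contains all candidates when $\kappa\leqslant1$. Let $\Pi$ be the law $\pi_s^{\otimes d}$ conditioned on $\B$. Replacing the prior of $z^*$ by $\Pi$ changes probabilities, and risks of $\B$-valued estimators, by $o(1)$. We make this replacement, keeping $m$ as the same function of the data.

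Let $\Pi_j$ be the posterior given the first $j$ measurements, and let $A_i$ be the $i$th row of $A$. For a law $Q$ on $\B$, let $m_Q$ and $C_Q$ be its mean and its covariance matrix.

\paragraph{Step 1: a held-out estimate.}
Let $\gamma\in(0,1)$ and $\delta'<\delta$. Run $k$ steps of Bayes-AMP on the first $n':=\lfloor\delta'd\rfloor$ measurements, rescaled by $\sqrt{n/n'}$. Let $z'$ be the projection of the result onto $\B$.

By state evolution, $\|z'\|^2$ and $\langle z',z^*\rangle$ have a common limit $q'$, which is continuous in $(s,\delta')$. At $\delta'=\delta$ it increases to $q$ as $k\to\infty$, uniformly on $\Sc$ by Dini's theorem. We can therefore choose $k$ and $\delta'<\delta$, independent of $s$, with $q'\geqslant q-\gamma$.

\paragraph{Step 2: a posterior with small covariance.}
As in \cite{RP}, we bound covariances by the gain from one more measurement. Write $m_j$, $C_j$ for the mean and covariance of $\Pi_j$. Consider the estimator
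\[
m_j+\vartheta\,C_jA_{j+1}\,(y_{s,j+1}-A_{j+1}\cdot m_j).
\]
By the Gaussian fourth moment formula, its Euclidean mean squared error is at most
\[
\E|z^*-m_j|^2-(2\vartheta-C\vartheta^2)\,\E\|C_j\|_F^2/n .
\]
Since $m_{j+1}$ is optimal, taking $\vartheta=1/C$ and summing over $j$ gives $\sum_{j<n}\E\|C_j\|_F^2\leqslant Cd^2$. So there is a deterministic $j\in[n-\sqrt n,n)$ with $\E\|C_j\|_F^2\leqslant Cd^{3/2}$. In particular, $\|C_j\|_{\op}/d=o(1)$.

By Bayes' formula, whose normalising constant is at most one,
\[
\E\KL(\Pi_j\|\Pi_n)\leqslant\E\int\sum_{i>j}\frac{(y_{s,i}-A_i\cdot z)^2}{2\sigma^2}\,d\Pi_j(z)\leqslant C\sqrt n .
\]

The risk of $m_j$ is at most that of $z'$, for every choice of $\gamma$. Hence it is asymptotically at most $M_s(t)$, the Bayes risk with all $n$ measurements. By orthogonality in the original model, $\|m_j-m\|=o(1)$. Thus $\tilde D(m_j)=E_s+o(1)$ and $\mathcal W_2(\hat\mu_{m_j},\nu)=o(1)$.

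\paragraph{Step 3: uniform concentration.}
Define
\[
\Psi_A(Q):=\frac{\sigma^2}d\KL(Q\|\Pi)+\frac12\int\|A(z-m_Q)\|^2dQ(z),\qquad F_0:=-\frac{\sigma^2}d\log\int e^{-d\tilde D/\sigma^2}d\Pi .
\]
Expanding the square gives
\begin{equation}\label{eq:gibbs}
\tilde D(m_Q)+\Psi_A(Q)=F_0+\frac{\sigma^2}d\KL(Q\|\Pi_n).
\end{equation}
Fix a constant $K$ such that, w.h.p., $\tilde D$ is $K$-Lipschitz and at most $K-1$ on $\B$. Then $F_0\leqslant K-1$. For $\theta>0$ and $z\in\B$, let
\[
F_A(z):=\inf\Big\{\min(K,\Psi_A(Q))+2K\|z-m_Q\|\ :\ \|C_Q\|_{\op}\leqslant\theta d\Big\}.
\]
This function is $2K$-Lipschitz in $z$. It is also $\sqrt{2K\theta}$-Lipschitz in $A$ for the Frobenius norm. Indeed, $A\mapsto\|AC_Q^{1/2}\|_F/\sqrt d$ is $\sqrt\theta$-Lipschitz, and $v\mapsto\min(K,v_0+v^2/2)$ is $\sqrt{2K}$-Lipschitz for each $v_0\in[0,\infty]$. Gaussian concentration gives
\[
\PP\big(|F_A(z)-\E F_A(z)|>\kappa\big)\leqslant2e^{-n\kappa^2/(4K\theta)} .
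\]
The ball $\B$ has a $\kappa$-net of size $(C/\kappa)^d$. Choosing $\theta$ small in terms of $\kappa$, a union bound gives $\sup_\B|F_A-\E F_A|\leqslant C\kappa$ w.h.p.

The function $\E F_A$ is invariant under permutations of the coordinates, because $\Pi$ and the law of $A$ are. So w.h.p.\ $F_A$ varies by at most $C\kappa$ on each permutation orbit.

\paragraph{Step 4: from candidates to laws.}
Taking $Q=\Pi_j$ in the infimum, Step 2 and \eqref{eq:gibbs} give $F_A(m_j)\leqslant F_0-E_s+o(1)$.

W.h.p., every candidate $z$ lies within $2\kappa$ of a permutation $\bar z$ of $m_j$, obtained by matching the sorted entries. By Step 3,
\[
\tilde D(\bar z)+F_A(\bar z)\leqslant F_0+C\kappa .
\]
Choose $Q$ attaining $F_A(\bar z)$ to within $\kappa$. For small $\kappa$ we must have $\Psi_A(Q)<K$, since $F_0\leqslant K-1$. Using \eqref{eq:gibbs} and the Lipschitz bound on $\tilde D$, we obtain
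\begin{equation}\label{eq:near}
\frac1d\KL(Q\|\Pi_n)+\|z-m_Q\|\leqslant C\kappa .
\end{equation}

\paragraph{Step 5: validation.}
Let
\[
S:=\frac n{d(n-n')}\sum_{i>n'}y_{s,i}\,(A_i\cdot z'),\qquad\mathcal T:=\{v\in\B:|S-\langle v,z'\rangle|>\gamma\}.
\]
Given $z^*$ and $z'$, the variable $S$ is an average of $n-n'$ independent terms. Each has mean $\langle z^*,z'\rangle$ and sub-exponential norm at most $C$.

The set $\mathcal T$ is determined by the data. So Bernstein's inequality gives
\[
\E\,\Pi_n(\mathcal T)=\PP(z^*\in\mathcal T)\leqslant2e^{-2c'd},
\]
where $c'>0$ depends on $\gamma$ and $\delta'$ but not on $\kappa$ or $s$. Hence w.h.p.\ $\Pi_n(\mathcal T)\leqslant e^{-c'd}$ and $|S-q'|\leqslant2\gamma$.

For $Q$ as in \eqref{eq:near}, the data processing inequality gives
\[
Q(\mathcal T)\leqslant\frac{\KL(Q\|\Pi_n)+\log2}{c'd}\leqslant\frac{C\kappa}{c'} .
\]
Outside $\mathcal T$ we have $\langle v,z'\rangle\geqslant q'-3\gamma$. So for small $\kappa$, every candidate satisfies $\langle z,z'\rangle\geqslant q'-4\gamma$ and $\|z\|^2\leqslant q+\gamma$. Therefore
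\[
\|z-z'\|^2\leqslant(q+\gamma)-2(q'-4\gamma)+(q'+\gamma)\leqslant11\gamma .
\]
Choosing $\gamma\leqslant r_0^2/44$ completes the proof. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{ap:main}

\subsection{The cut-offs}

Let $\varphi_1(z)=z^2$, and let $\varphi_2,\varphi_3,\ldots\in C_c^\infty(\RR)$ be dense in $C_0(\RR)$. We claim that there are $J\in\mathbb N$ and $\vartheta>0$ such that, for all $s\in\Sc$ and all laws $\mu$ with finite variance,
\[
V_s(\mu):=\sum_{j\leqslant J}\Big(\int\varphi_j\,d(\mu-\nu_s)\Big)^2\leqslant2\vartheta\quad\Longrightarrow\quad\mathcal W_2(\mu,\nu_s)<\kappa .
\]
Otherwise there would be counterexamples $(\mu_J,s_J)$ with $J\to\infty$, $\vartheta\to0$ and $s_J\to s$. Then $\mu_J\to\nu_s$ weakly and in second moment, hence in $\mathcal W_2$. As $\nu_{s_J}\to\nu_s$ too, this is a contradiction.

Take a smooth $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,\vartheta]$ and to $0$ on $[2\vartheta,\infty)$, and put
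\[
\chi_s(x):=\chi\big(V_s(\hat\mu_{x+\sqrt s\zeta})\big).
\]
Each of the averages in $V_s$ has a $C$-Lipschitz gradient in $x$, and is $\mathcal W_2$-Lipschitz on bounded sets. Also $\|x+\sqrt s\zeta\|\leqslant C$ on the support of $\chi_s$. This gives \eqref{eq:cutoff} and the stated bounds.

It follows that each $U_k$ is bounded, with a bounded Lipschitz gradient. So properties (1)--(3) of the theorem hold whenever $\|\zeta\|\leqslant2$.

\subsection{Locating the critical points}

We choose the parameters in this order: $\alpha$ small, $\Delta$ small, $p$ large, and $\iota$ small. Then $d\to\infty$. The constants $c,C$ depend on none of these. Write $p':=p/2-1$.

We work on the event that $\|\zeta\|\leqslant2$, that $\|A\|_{\op}+\|y\|\leqslant C$, and that Propositions~\ref{prop:point}--\ref{prop:rigid} hold at the finitely many grid points. This event holds w.h.p. By \eqref{eq:reg},
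\begin{equation}\label{eq:gap}
c\Delta\leqslant E_k-E_{k-1}\leqslant C\Delta .
\end{equation}

\paragraph{Step 1: neighbouring stages.}
Let $k\geqslant1$. By \eqref{eq:lips} and \eqref{eq:gap}, $W_k(x_{k-1})\leqslant C\Delta\leqslant\kappa$ and $D(x_{k-1})\leqslant E_k$. Rigidity gives $\|x_{k-1}-x_k\|\leqslant r_0$. As $\|\nabla(D+P_k)(x_{k-1})\|\leqslant C\Delta$, local convexity improves this to $\|x_{k-1}-x_k\|\leqslant C\Delta$.

Expanding $D+P_{k-1}$ about $x_{k-1}$ gives $(D+P_{k-1})(x_k)\leqslant E_{k-1}+C\Delta^2+o(1)$. Hence
\[
P_{k-1}(x_k)-P_k(x_k)\leqslant E_{k-1}-E_k+C\Delta^2+o(1)\leqslant-c\Delta .
\]
The function $P_{k-1}-P_k$ is $C\Delta$-Lipschitz near $x_k$. So there is a constant $r_1>0$ such that
\begin{equation}\label{eq:behind}
\|x-x_k\|\leqslant r_1\quad\Longrightarrow\quad P_{k-1}(x)\leqslant P_k(x)-c\Delta .
\end{equation}

Next, let $0\leqslant k<N$ and $\|x-x_k\|\leqslant\Delta^{1/3}$. Then $W_{k+1}(x)$ and $P_{k+1}(x)$ are at most $C\Delta^{1/3}<\min(\kappa',\alpha)$. Thus
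\begin{equation}\label{eq:ahead}
k<N\ \text{ and }\ \|x-x_k\|\leqslant\Delta^{1/3}\quad\Longrightarrow\quad U_{k+1}(x)>0 .
\end{equation}

Now fix any $x$ with $\|\nabla\J_y(x)\|\leqslant\iota$, where
\begin{equation}\label{eq:grad}
\nabla\J_y=(2D)^{p'}\nabla D+\Lambda_0\nabla P_0-\sum_{j=1}^N\Lambda_j\nabla U_j .
\end{equation}
Call $j$ \emph{active} if $U_j(x)>0$. Since $U_j$ is non-negative and $C^1$, we have $\nabla U_j(x)=0$ for every inactive $j$.

\paragraph{Step 2: some index is active.}
Suppose not. Then $\nabla\J_y(x)$ equals the gradient at $x$ of $\frac1p\|y-A\cdot\|^p+\Lambda_0P_0$. This function is $c\Lambda_0$-strongly convex. Its gradient at $x_0$ is $o(1)$, because $(2D(x_0))^{p'}\to\Lambda_0$. So $\|x-x_0\|\leqslant\Delta$ for small $\iota$, and \eqref{eq:ahead} makes the index $1$ active. This is a contradiction.

Let $k\geqslant1$ be the largest active index. Then $W_k(x)<\kappa$, $P_k(x)<\alpha$ and $\|x\|\leqslant C$.

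\paragraph{Step 3: the residual is small.}
We claim that $D(x)\leqslant E_k+\Delta$. If not, the convexity of $D$ gives
\[
\|\nabla D(x)\|\geqslant\frac{D(x)-D(x_k)}{\|x-x_k\|}\geqslant c\Delta .
\]
For $\iota\leqslant\Lambda_0$, dividing \eqref{eq:grad} by $\Lambda_k$ then gives $(1+\Delta/E_k)^{p'}c\Delta\leqslant C(N+1)$. This is false for large $p$.

Rigidity now gives $\|x-x_k\|\leqslant r_0$. By local convexity,
\[
c\|x-x_k\|^2\leqslant D(x)+P_k(x)-E_k+o(1)\leqslant\alpha+2\Delta .
\]
So $\|x-x_k\|\leqslant C\sqrt\alpha$. For small $\alpha$ this has three consequences:
\begin{itemize}
\item $\chi_k=1$ near $x$, and also $\chi_{k-1}=1$ near $x$ if $k\geqslant2$;
\item $P_{k-1}(x)\leqslant\alpha-c\Delta$, by \eqref{eq:behind};
\item $\|\nabla D(x)\|\geqslant c$ and $\|\nabla(D+P_k)(x)\|\leqslant C\sqrt\alpha$.
\end{itemize}

\paragraph{Step 4: the residual is not too small.}
By Step 3,
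\[
\nabla\R(x)=\Omega_k\nabla P_k(x)+\Omega_{k-1}\nabla P_{k-1}(x)+v,\qquad\Omega_k:=\Lambda_k(\alpha-P_k(x))>0 .
\]
If $k\geqslant2$, then $\Omega_{k-1}=\Lambda_{k-1}(\alpha-P_{k-1}(x))$ and $\|v\|\leqslant CN\Lambda_{k-2}$. If $k=1$, then $\Omega_0=\Lambda_0$ and $v=0$. In both cases
\[
\Omega:=\Omega_k+\Omega_{k-1}\geqslant c\Delta\Lambda_{k-1}.
\]
By \eqref{eq:gap}, the ratio of consecutive weights is at most $(1-c\Delta)^{p'}$. So $\|v\|+\iota\leqslant\Delta\Omega$ for large $p$ and small $\iota$.

Put $\lambda:=(2D(x))^{p'}/\Omega$. Dividing \eqref{eq:grad} by $\Omega$ and using \eqref{eq:lips},
\begin{equation}\label{eq:mult}
\|\lambda\nabla D(x)+\nabla P_k(x)\|\leqslant C\Delta .
\end{equation}
Comparing this with the last item of Step 3 gives $|\lambda-1|\leqslant C\sqrt\alpha\leqslant\frac12$. Hence, for large $p$,
\[
D(x)\geqslant(c\Delta)^{1/p'}E_{k-1}\geqslant E_{k-1}-\Delta .
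\]
Together with Step 3, this shows that $|D(x)-D(x_k)|\leqslant C\Delta$.

\paragraph{Step 5: only the last stage survives.}
Let $u:=x-x_k$. Since $D$ is quadratic, $\langle\nabla D(x),u\rangle=D(x)-D(x_k)+\frac12\|Au\|^2$. Local convexity and \eqref{eq:mult} give
\begin{align*}
c\|u\|^2&\leqslant\langle\nabla(D+P_k)(x),u\rangle+o(1)\\
&\leqslant|1-\lambda|\,|\langle\nabla D(x),u\rangle|+C\Delta\\
&\leqslant C\sqrt\alpha\,\|u\|^2+C\Delta .
\end{align*}
For small $\alpha$, it follows that $\|u\|\leqslant C\sqrt\Delta\leqslant\Delta^{1/3}$. By \eqref{eq:ahead} and the maximality of $k$, we must have $k=N$. Therefore
\[
\|x-x^*\|^2\leqslant M_{s_-}(t_{s_-})+C\sqrt\Delta+o(1)\leqslant e(\sigma)+\eps .
\]

\subsection{Freezing $\zeta$ and perturbing the data}

The event used above has probability tending to one over $(\zeta,x^*,A,w)$. By Fubini's theorem, there are deterministic vectors $\zeta=\zeta^{(d)}$, with $\|\zeta\|\leqslant2$, for which its conditional probability tends to one. We fix these, so that $\R$ is deterministic.

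It remains to allow $y'\neq y$. We first bound the critical points, as in \cite{SBMS}. Let $\|y'-y\|\leqslant1$ and $\|\nabla\J_{y'}(x)\|\leqslant1$. The fidelity is convex, so properties (2) and (3) give
\[
L^{-1}\|x\|^2\leqslant\langle\nabla\J_{y'}(x)-\nabla\J_{y'}(0),x\rangle+2L\|x\| .
\]
Thus $x$ lies in a ball whose radius is independent of $d$. On that ball, $\nabla\J_{y'}(x)$ is $L'$-Lipschitz in $y'$, with $L'$ independent of $d$. Replacing $\iota$ by $\min(1,\iota)/(1+L')$ reduces Definition~\ref{def:opt} to the case $y'=y$. \qed

\section{Proofs of Theorems~\ref{thm:iff} and~\ref{thm:gd}}\label{ap:rest}

\begin{proof}[Proof of Theorem~\ref{thm:iff}]
Couple the data at two noise levels $\sigma,\sigma'$ through the same $x^*$, $A$ and $w$. The distance between the two data vectors then tends to $|\sigma'-\sigma|\sqrt\delta$.

Assume (a). At each $\sigma$, Theorem~\ref{thm:main} gives a scheme that is $(\eps/2,\iota_\sigma)$-optimal. By the coupling and the continuity of $e$, it is $(\eps,\iota_\sigma/2)$-optimal at all nearby levels. A finite subcover of $\Sigma$ gives (b).

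Conversely, let $\sigma_c$ be a transition level, with minimisers $t_-<t_+$. Suppose that (b) holds, and apply it with
\[
\eps:=\tfrac12\big(M(t_+)-M(t_-)\big)>0,\qquad\Sigma:=[\sigma_c/2,2\sigma_c].
\]
Choose non-transition levels $\sigma<\sigma_c<\sigma'$ in $\Sigma$ with $(\sigma'-\sigma)\sqrt\delta<\iota$. Take a scheme that is $(\eps,\iota)$-optimal at $\sigma$, and apply it to the data $y'$ at level $\sigma'$.

The function $\J_{y'}$ is $C^1$ and bounded below. By Ekeland's principle, the open set $\{\|\nabla\J_{y'}\|<\iota\}$ is non-empty. Take its first point in a fixed enumeration of $\mathbb Q^d$, and clip the entries to the convex hull of $\operatorname{supp}\pi$. Clipping does not increase the error.

This defines a bounded measurable estimator from $(A,y')$. By Definition~\ref{def:opt} and Note~\ref{nb:jump}, its risk is asymptotically at most
\[
e(\sigma)+\eps\leqslant M(t_-)+\eps<M(t_+)\leqslant e(\sigma').
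\]
This contradicts Theorem~\ref{thm:replica}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gd}]
W.h.p., $\J_y\leqslant C_1$ on the ball of radius $r$, with $C_1$ independent of $d$. By property (3), the set $\{\J_y\leqslant C_1\}$ lies in a ball of radius $C_2$. On the ball of radius $C_2+1$, the gradient $\nabla\J_y$ is $C_3$-Lipschitz and bounded by $C_3$. Both $C_2$ and $C_3$ are independent of $d$.

Take $\tau=1/C_3$. By the descent lemma, the iterates stay in $\{\J_y\leqslant C_1\}$, and each step before stopping lowers $\J_y$ by at least $\iota^2/(2C_3)$. Since $\J_y\geqslant0$, there are at most $2C_1C_3/\iota^2$ such steps. The error bound is Theorem~\ref{thm:main}.
\end{proof}

\end{document}
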